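\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Glo}{\mathrm{Glo}}
\newcommand{\Span}{\mathrm{Span}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\PrL}{\CAlg(\mathrm{Pr}^{\mathrm L}_{\mathrm{st}})}
\newcommand{\ab}{\mathrm{ab}}
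\newcommand{\op}{\mathrm{op}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Ell}{\mathcal{E}\ell\ell}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sq}{\mathord{/\!\!/}}

\begin{document}

\title{Integral power operations on equivariant topological modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barthel, Berwick-Evans, and Stapleton used covers of super tori to define power operations on complexified equivariant elliptic cohomology. We lift these operations to integral equivariant $\TMF$. More precisely, we show that global $\TMF$ admits norms along all finite-index inclusions of compact Lie groups, and that the space of coherent choices of such norms is contractible. For finite groups this proves the conjecture that equivariant $\TMF$ is an ultracommutative ring spectrum. We compute the norms in terms of isogenies and deduce that the character map carries the resulting power operations to the geometric ones.
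\end{abstract}

\maketitle

\section{Introduction}

Power operations carry information about a cohomology theory that is invisible to its ring structure. In equivariant K-theory they come from tensor powers of vector bundles. No comparable cocycles are known for topological modular forms, but the Stolz--Teichner program predicts that $2|1$-dimensional field theories supply them. Guided by this prediction, Barthel, Berwick-Evans, and Stapleton \cite{BBS} evaluated field theories on finite covers of super tori. For a finite group $G$ they obtained operations
\[
\PP_n\colon \Ell_G(X)\longrightarrow \Ell_{G\wr\Sigma_n}(X^{\times n})
\]
on complexified equivariant elliptic cohomology. In dimension $1|1$ they identified the analogous operations with the Chern characters of Atiyah's. In dimension $2|1$ there were no integral operations to compare with.

This paper has three goals. The first is to construct power operations on integral equivariant $\TMF$, with all their higher coherences, and to prove that this structure is unique. The second is to compute them in terms of isogenies. The third is to carry out the missing comparison. In brief:

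\begin{thm*}
The geometric power operations in dimension $2|1$ are the characters of power operations on integral equivariant $\TMF$. The latter exist for all compact Lie groups and come from an essentially unique coherent system of norms.
\end{thm*}

On the field-theoretic side, Grady and Pavlov \cite{GP} have extended the construction of \cite{BBS} to fully extended field theories. On the homotopical side, the link between power operations and isogenies goes back to Ando \cite{Ando}. It was developed for Morava E-theory in \cite{AHS,BS} and for equivariant Tate K-theory by Ganter \cite{Ganter}; isogenies of oriented elliptic curves are studied in \cite{GN}. Gepner and Meier \cite{GM} and Gepner, Linskens, and Pol \cite{GLP} constructed the global $\mathbb E_\infty$-ring $\TMF_{\rm gl}$. The conjecture that it is ultracommutative is recorded by Balderrama, Davies, and Linskens \cite[\S1]{BDL}. They announce a construction of norms on geometric fixed points from isogenies which, combined with their algebraic model, will prove the conjecture \emph{rationally}, for finite groups. To our knowledge this is the closest earlier result.

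\subsection*{Norms on equivariant $\TMF$}
A \emph{normed structure} on a global $\mathbb E_\infty$-ring $R$ is a coherent system of ring maps $N_K^GR_K\to R_G$, one for each finite-index inclusion $K\subset G$ of compact Lie groups; see Definition~\ref{def:normed}.

\begin{thma}[Section~\ref{sec:construct}]
The space of normed structures on $\TMF_{\rm gl}$ is contractible. In particular, the restriction of $\TMF_{\rm gl}$ to finite groups refines to an ultracommutative ring spectrum. For every compact Lie group $G$ and $G$-space $X$ there are natural operations
\[
P_n\colon \TMF^0_G(X)\longrightarrow \TMF^0_{G\wr\Sigma_n}(X^{\times n}),
\]
and these form a consistent set of power operations.
\end{thma}

Integrally, it is not enough to construct norms on geometric fixed points. One must also match them, coherently in all groups, with the maps into Tate constructions that the $\mathbb E_\infty$-structure already provides. We obtain this matching from a uniqueness statement. If a norm is required to be natural in an auxiliary torus, then on each piece of an isotropy separation square it determines an isogeny with prescribed kernel. The space of such isogenies is contractible, so the pieces glue in exactly one way.

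The idea that tori make maps of global rings rigid is due to Linskens, Meier, and Neugebauer \cite{LMN}, building on \cite{GLP}. They use it to compute the endomorphisms of global K-theory. Section~\ref{sec:rigid} is close to their work. The new step is to prove rigidity for maps \emph{out of a norm}.

\subsection*{Computing norms by isogenies}
For a finite abelian group $A$, the fixed points $\TMF^A$ are the functions on the moduli of oriented elliptic curves $E$ with a homomorphism $u\colon\widehat A\to E$.

\begin{thmb}[Theorem~\ref{thm:isogeny}]
Let $K\subset A$ be finite abelian groups. Over the locus where $u$ embeds $\widehat{A/K}$ as a subgroup $H\subset E$, the norm from $K$ to $A$ is the ring map induced by $(E,u)\mapsto(E/H,\ \bar u\colon\widehat K\to E/H)$.
\end{thmb}

\subsection*{Comparing with the geometric power operations}
Let $\ch$ be the character map, recalled in Section~\ref{sec:character}.

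\begin{thmc}[Section~\ref{sec:character}]
For every finite group $G$ and compact $G$-manifold $X$, the following square commutes:
\[
\xymatrix{\TMF^0_G(X)\ar[r]^-{P_n}\ar[d]_{\ch}&\TMF^0_{G\wr\Sigma_n}(X^{\times n})\ar[d]^{\ch}\\
\Ell_G(X)\ar[r]^-{\PP_n}&\Ell_{G\wr\Sigma_n}(X^{\times n}).}
\]
In particular, the geometric power operations preserve integral classes.
\end{thmc}

\begin{rmk*}
We neither use nor prove the Stolz--Teichner conjecture. A strictly commutative point-set model is asserted only for finite groups, where it follows from \cite{LLP}. For groups of positive dimension, Theorem A concerns normed structures in the sense of Definition~\ref{def:normed}.
\end{rmk*}

\subsection*{Notation and conventions}
Categories are $\infty$-categories and rings are $\mathbb E_\infty$-rings. Schemes and stacks are nonconnective spectral ones, and $(-)^\heartsuit$ denotes the underlying classical object. A monomorphism of spaces is an inclusion of components. Kan extensions of sections of a fibration are relative Kan extensions \cite[\S4.3.2]{HTT}.

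The global orbit category $\Glo$ has an object $\B G$ for each compact Lie group $G$, and $\Map(\B K,\B G)=\Hom(K,G)_{hG}$. Global spaces are presheaves on $\Glo$. We write $\cT\subset\Glo_\ab\subset\Glo$ for the full subcategories of tori and of abelian groups, $\T$ for the circle, $\widehat A$ for the character group, and $D$ for Spanier--Whitehead duality.

\section{Normed structures on global rings}

In this section we define normed structures and reduce their existence and uniqueness to the contractibility of certain mapping spaces.

\subsection{Norms and power operations}
Let $\G$ be the category of finite coproducts of objects of $\Glo$. A map in $\G$ is \emph{faithful} if it is injective on isotropy groups. It is a \emph{finite cover} if, in addition, the images have finite index. Finite covers are stable under base change. Hence there is a category $\Span(\G)$ whose morphisms are the spans $Y_0\xleftarrow{g}Y\xrightarrow{f}Y_1$ with $f$ a finite cover.

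Genuine equivariant spectra form a functor $Y\mapsto\Sp^Y$ from $\Span(\G)$ to symmetric monoidal categories; see Appendix~\ref{app:norms}. The span above acts by $f_\otimes g^*$, where $g^*$ is restriction and $f_\otimes$ is the norm. The norm preserves filtered colimits and commutes with $\Sigma^\infty$. On pointed equivariant spaces, its fixed points at an orbit $U\to Y_1$ are
\begin{equation}\label{eq:fixed}
(f_\otimes X)(U)=\bigwedge_{U'\in\pi_0(U\times_{Y_1}Y)}X(U').
\end{equation}
For $f\colon\B K\to\B G$ we write $f_\otimes=N_K^G$, so that $N_K^G(X_+)=\Map_K(G,X)_+$.

Let $\cA\to\Span(\G)$ be the cocartesian fibration with fibers $\CAlg(\Sp^Y)$. Following \cite{LNP}, a \emph{global ring} is a section $R$ of $\cA$ over $\G^\op$ that takes faithful maps to cocartesian edges.

\begin{defn}\label{def:normed}
A \emph{normed structure} on a global ring $R$ is an extension of $R$ to a section of $\cA$ over $\Span(\G)$.
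\end{defn}

If we forget the algebra structures and restrict to finite groups, we obtain a section of $\Sp^\bullet$ over spans of finite groupoids that is cocartesian on faithful backward maps. By \cite[Theorem B]{LLP}, such sections are equivalent to Schwede's ultracommutative ring spectra for the family of finite groups. The multiplication defined by the fold maps agrees with the original one by the Eckmann--Hilton argument.

Given a normed structure, a span acts on a class $x\colon\Sigma^\infty_+X\to R_{Y_0}$ by forming
\[
f_\otimes g^*\Sigma^\infty_+X\longrightarrow f_\otimes g^*R_{Y_0}\longrightarrow R_{Y_1}.
\]
We define $P_n\colon R^0_G(X)\to R^0_{G\wr\Sigma_n}(X^{\times n})$ to be the action of the span used in \cite[\S2.1]{BBS}, namely
\begin{equation}\label{eq:span}
\B G\xleftarrow{\ \mathrm{ev}\ }\underline n\sq(G\wr\Sigma_n)\longrightarrow\B(G\wr\Sigma_n).
\end{equation}

\begin{lem}\label{lem:consistent}
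The operations $P_n$ are consistent. That is, after restriction along the standard inclusions of wreath products,
\[
P_{j+k}(x)=P_j(x)P_k(x),\qquad P_{jk}(x)=P_j(P_k(x)),\qquad P_k(x)P_k(y)=P_k(xy).
\]
\end{lem}
\begin{proof}
The action is compatible with composition of spans and turns disjoint unions of covers into products. The first identity follows from the decomposition $\underline{j+k}=\underline j\sqcup\underline k$, and the second from the tower of covers $\underline{jk}\to\underline j\to\pt$. The third holds because the norms are ring maps.
\end{proof}

\subsection{A criterion for existence and uniqueness}
For $Y\in\G$, let $\cD(Y)$ be the category of all sections of $\cA$ over $(\G_{/Y})^\op$. A global ring $R$ restricts to an object $R|_Y\in\cD(Y)$. A map $g\colon Y'\to Y$ gives a restriction functor $g^*\colon\cD(Y)\to\cD(Y')$. A finite cover $f\colon Y'\to Y$ gives $f_\otimes\colon\cD(Y')\to\cD(Y)$ by the formula
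\begin{equation}\label{eq:globalnorm}
(f_\otimes S)_Z=(Z\times_YY'\to Z)_\otimes\,S_{Z\times_YY'}.
\end{equation}
The next proof makes this functoriality precise.

\begin{prop}\label{prop:criterion}
Suppose that $\Map_{\cD(Y)}(f_\otimes R|_{Y'},R|_Y)$ is contractible for every finite cover $f\colon Y'\to Y$. Then the space of normed structures on $R$ is contractible.
\end{prop}
\begin{proof}
Form spans in the arrow category $\mathrm{Ar}(\G)$, allowing all backward maps and taking as forward maps the pullback squares whose map on targets is a finite cover. Source and target give functors
\[
s,t\colon\Span(\mathrm{Ar}(\G))\longrightarrow\Span(\G),
\]
and identity arrows give a common section $d$. The fiber of $t$ over $Y$ is $(\G_{/Y})^\op$. A morphism from $Z_0\to Y_0$ to $Z_1\to Y_1$ over a span $Y_0\leftarrow Y\to Y_1$ is a map $Z_1\times_{Y_1}Y\to Z_0$ over $Y_0$. Thus $t$ is locally cartesian with transport $Z_1\mapsto Z_1\times_{Y_1}Y$. These transports compose, so $t$ is a cartesian fibration.

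The direct image of a cocartesian fibration along a cartesian fibration is a cocartesian fibration, and its cocartesian edges are those that take cartesian edges to cocartesian ones \cite[\S5.3.6]{Kerodon}. Hence $\cD=t_*s^*\cA$ is a cocartesian fibration over $\Span(\G)$, with fibers $\cD(Y)$ and with transport as described above.

Let $\cD_0\subset\cD$ be the full subcategory on the objects equivalent to some $R|_Y$. Since $g^*R|_{Y_0}=R|_Y$, the hypothesis says that $\cD_0\to\Span(\G)$ is fully faithful. It is therefore an equivalence, and the section $Y\mapsto R|_Y$ of $\cD$ over $\G^\op$ has a contractible space of extensions to $\Span(\G)$. This is also the space of extensions of $s^*R$ to a section of $s^*\cA$. Pulling back along $s$ and $d$ exhibits the space of normed structures on $R$ as a retract of it.
\end{proof}

For a global space $Y$, let $\cD_\ab(Y)$ be the category of sections of $\cA$ over $((\Glo_\ab)_{/Y})^\op$. Limits and finite coproducts in $\cD_\ab(Y)$ are computed pointwise; in particular, the coproduct is the tensor product. Since $Y\mapsto(\Glo_\ab)_{/Y}$ preserves colimits, we have
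\begin{equation}\label{eq:descent}
\cD_\ab(\operatorname{colim}Y_i)\simeq\lim\cD_\ab(Y_i).
\end{equation}

\section{Rigidity of equivariant elliptic cohomology}\label{sec:rigid}

We now recall global $\TMF$ and prove the form of its universal property that we need. Lemma~\ref{lem:unique} and Proposition~\ref{prop:rigid} are variants of results in \cite{LMN}; compare Theorems C and B.3.10 there. The case of tori in Lemma~\ref{lem:iota} is also known; see the discussion following \cite[Theorem C]{LMN}. We include proofs.

\subsection{Equivariant $\TMF$ and its modules}

\begin{defn}
Let $\cC\colon\cT^\op\to\PrL$ be a functor and $F\colon\Sp^\bullet\to\cC$ a natural transformation. For a torus $T$ with base point $e\colon\pt\to\B T$, evaluation at $1\in T$ gives a map $e^*F_T(DT_+)\to\one$. We call $F$ \emph{admissible} if the adjoint map $F_T(DT_+)\to e_*\one$ is an equivalence for all $T$.
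\end{defn}

The proof of the following lemma is given in Appendix~\ref{app:unique}.

\begin{lem}\label{lem:unique}
The space of admissible transformations $\Sp^\bullet\to\cC$ is empty or contractible.
\end{lem}

Let $\cE\to\cM$ be the universal oriented elliptic curve \cite[\S7.2]{Ell2}, so that $\TMF=\Gamma(\cM,\cO)$. A \emph{chart} is a ring $O$ with an \'etale map $\Spec O\to\cM$. We use three results from the literature.

\begin{enumerate}
\item[(E1)] A preoriented abelian group object $E$ determines a functor $\B A\mapsto E_A=\Hom(\widehat A,E)$ on $\Glo_\ab$. Restriction to tori identifies preoriented abelian group objects with finite-product-preserving functors on $\cT$ \cite[\S3]{GM}, \cite[\S14]{GLP}.
\item[(E2)] There is an admissible transformation $F\colon\Sp^\bullet\to\QCoh(\cE_\bullet)$ over $\cT^\op$. The global ring $R=\TMF_{\rm gl}$ is obtained on tori by applying the right adjoint of $F_T$ to $\cO$. Its values on abelian groups are restricted from tori \cite{GLP}, \cite[Theorem A]{LMN}. It is right Kan extended from $\Glo_\ab^\op$ to $\G^\op$; this is the right induction of \cite[\S7.1]{LMN}.
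\item[(E3)] The functor $\Gamma\colon\QCoh(\cM)\to\Mod_\TMF$ is an equivalence, and the map from $\cM^\heartsuit$ to the moduli stack $\cM_{\rm FG}$ of formal groups is affine \cite[Theorem 7.2 and its proof]{MM}.
\end{enumerate}

For a chart $O$, the stack $\cM\times\Spec O$ has underlying stack $\cM^\heartsuit\times_{\cM_{\rm FG}}\Spec\pi_0O$. By (E3) it is affine, with ring of functions $\TMF\otimes O$. Hence, as in \cite{Gregoric},
\begin{equation}\label{eq:affine}
\cM(C)\simeq\Map_{\CAlg}(\TMF,C)\qquad\text{for every $O$-algebra $C$.}
\end{equation}

Let $E$ be an elliptic curve over a ring $C$, with zero section $e$. The fiber $\cO(-e)$ of $\cO\to e_*\cO$ is a line bundle. For $n\ge1$, the vanishing of $H^1$ gives $\pi_0\Gamma(E,\cO(ne))=H^0(E^\heartsuit,\cO(ne))$, and $\Gamma(E,\cO(e))$ is free on the canonical section. The nonvanishing loci of sections of $\cO(3e)$ are affine and cover $E$. Therefore the $\cO(ne)$ are compact generators of $\QCoh(E)$, their external products generate $\QCoh(E^r)$, and $\QCoh(E^r)$ is the $r$th tensor power of $\QCoh(E)$ over $C$. By (E3), these last statements also hold for $\cE$ over $\TMF$. Admissibility shows that $F_\T$ takes $S^0\to S^\C$ to $\cO\to\cO(e)$.

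\begin{lem}\label{lem:iota}
There are fully faithful symmetric monoidal left adjoints
\[
\iota_A\colon\QCoh(\cE_A)\longrightarrow\Mod_{R_A}(\Sp^A),
\]
natural in $\B A\in\Glo_\ab^\op$. For a torus $T$, the functor $\iota_T$ is an equivalence and $\iota_TF_T=R_T\otimes-$. In particular, $(\iota_AM)^L=\Gamma(\cE_L,M|_{\cE_L})$ for every closed subgroup $L\subset A$.
\end{lem}
\begin{proof}
The category $\Sp^T$ is generated by compact dualizable objects, and the image of $F_T$ contains compact generators. Thus the right adjoint of $F_T$ is conservative, preserves colimits, and satisfies the projection formula. By \cite[Proposition 5.29]{MNN}, the natural functor $\Mod_{R_T}(\Sp^T)\to\QCoh(\cE_T)$ is an equivalence. Let $\iota_T$ be its inverse.

For general $A$, choose an embedding $A\subset T$ and put $T'=T/A$. The cobar construction $\B(T\times T'^{\times\bullet})$ is a cosimplicial object under $\B A$. Mapping it into $\B T''$, for a torus $T''$, gives a simplicial resolution of $\Map(\B A,\B T'')$, because $\Hom(-,T'')$ is exact. So the left Kan extension of $\QCoh(\cE_\bullet)$ from $\cT^\op$ has value
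\[
\QCoh(\cE_T)\otimes_{\QCoh(\cE_{T'})}\QCoh(\cM)
\]
at $A$. This is $\QCoh(\cE_A)$, since the zero section of $\cE_{T'}$ is affine. Hence $\iota$ extends uniquely to $\Glo_\ab^\op$. By admissibility, $\iota_A$ is the canonical functor
\[
\Mod_{R_T\otimes D(T/A_+)}(\Sp^T)\longrightarrow\Mod_{R_A}(\Sp^A).
\]
The coinduction of the restriction of a $T$-spectrum $M$ is $M\otimes D(T/A_+)$. So this functor is fully faithful on the free modules on compact objects. It preserves compactness and colimits, and is therefore fully faithful. The formula for fixed points follows from naturality and the full faithfulness of $\iota_L$.
\end{proof}

\subsection{Recovering an elliptic curve from its sheaves}

\begin{lem}\label{lem:mono}
Let $V$ and $W$ be quasi-compact separated schemes over a ring $C$. The map from $\Map_C(V,W)$ to the space of $C$-linear morphisms $\QCoh(W)\to\QCoh(V)$ in $\PrL$ is a monomorphism. Lying in its image is a Zariski local condition on $V$.
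\end{lem}
\begin{proof}
Let $W'$ be the sheaf sending a $C$-algebra $C'$ to the space of $C$-linear morphisms $\QCoh(W)\to\Mod_{C'}$. It suffices to show that $W\to W'$ is a monomorphism. For an affine open $j\colon U\to W$, the algebra $j_*\cO$ is idempotent, with module category $\QCoh(U)$. Thus $U\to W'$ is the inclusion of those functors that invert $\cO\to j_*\cO$. If pullback along $w\colon\Spec C'\to W$ inverts this map, then the affine open $w^{-1}U$ has ring of functions $C'$, so $w$ factors through $U$. Hence $U\times_{W'}W=U$ for all $U$, which proves the claim.
\end{proof}

\begin{prop}\label{prop:rigid}
Let $C$ be an algebra over a chart, let $E'$ be an oriented elliptic curve over $C$, and let $F'\colon\Sp^\bullet\to\QCoh(E'_\bullet)$ be admissible. The space of transformations
\[
\Theta\colon\QCoh(\cE_\bullet)\longrightarrow\QCoh(E'_\bullet)
\]
equipped with an equivalence $\Theta F\simeq F'$ is contractible. Its point is pullback along the map $E'_\bullet\to\cE_\bullet$ classifying $E'$.
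\end{prop}
\begin{proof}
By Lemma~\ref{lem:unique}, this is the space of those $\Theta$ for which $\Theta F$ is admissible. Equivalently, the canonical maps $\Theta_T(e_*\cO)\to e_*\cO$ are equivalences. Evaluation at the trivial torus maps this space to $\Map(\TMF,C)$, which by \eqref{eq:affine} is the space of oriented elliptic curves $E''$ over $C$. The fiber over $E''$ is the space of $C$-linear transformations $\Theta\colon\QCoh(E''_\bullet)\to\QCoh(E'_\bullet)$ satisfying the same condition. We claim that this fiber is the space of isomorphisms $E'\simeq E''$ of oriented elliptic curves. The proposition follows, since the space of pairs $(E'',E'\simeq E'')$ is contractible.

By (E1) and Lemma~\ref{lem:mono}, the isomorphisms form a union of components of the fiber. It remains to show that, for every $\Theta$ in the fiber, each $\Theta_T$ is pullback along an isomorphism. As $\Theta_T$ is a tensor power of $\Theta_\T$, we may take $T=\T$ and write $\Theta=\Theta_\T$.

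The functor $\Theta$ preserves $\cO\to e_*\cO$, hence also the line bundles $\cO(ne)$ and the canonical maps between them. Consider the comparison map $\Gamma(E'',M)\to\Gamma(E',\Theta M)$. It is an equivalence for $M=e_*\cO\otimes M'$, since both sides are $e^*M'$. It is an equivalence for $M=\cO(e)$, since both sides are free on the canonical section. The cofiber sequences
\[
\cO((n-1)e)\longrightarrow\cO(ne)\longrightarrow e_*\cO\otimes\cO(ne)
\]
then show that it is an equivalence for all $\cO(ne)$, $n\in\mathbb Z$. These are compact generators on both sides, so $\Theta$ is an equivalence of categories.

For $\sigma\in\pi_0\Gamma(E'',\cO(3e))$, the functor $\Theta$ takes $\cO[\sigma^{-1}]$ to $\cO[\Theta(\sigma)^{-1}]$. Thus, over the affine open where $\Theta(\sigma)$ does not vanish, $\Theta$ is pullback along a map of schemes. These opens cover $E'$, because $\Theta$ is bijective on sections of $\cO(3e)$. By Lemma~\ref{lem:mono}, $\Theta$ is pullback along a map $E'\to E''$. The same argument applies to $\Theta^{-1}$, so this map is an isomorphism.
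\end{proof}

\section{Constructing the norms}\label{sec:construct}

The goal of this section is to verify the hypothesis of Proposition~\ref{prop:criterion} for $R=\TMF_{\rm gl}$. We first treat the cover $\pt\to\B Q$ for a finite abelian group $Q$, allowing coefficients in the target so that we can argue by induction.

\subsection{Coefficients}
Let $N_Q\in\cD_\ab(\B Q)$ be the norm \eqref{eq:globalnorm} of $R|_\pt$ along $\pt\to\B Q$. Its value on a surjection $A\to Q$ with kernel $K$ is $N_K^AR_K$. For $C\in\CAlg(\QCoh(\cE_Q))$, define $R[C]\in\cD_\ab(\B Q)$ by
\[
R[C]_A=\iota_A(\alpha^*C)\qquad\text{for }\alpha\colon\B A\to\B Q.
\]
Thus $R[\cO]=R|_{\B Q}$. Both $N_Q$ and $R[C]$ take faithful maps to cocartesian edges.

\begin{thm}\label{thm:key}
For every finite abelian group $Q$ and every $C\in\CAlg(\QCoh(\cE_Q))$, the space $\Map_{\cD_\ab(\B Q)}(N_Q,R[C])$ is contractible.
\end{thm}

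Let $\rho$ be the sum of the nontrivial characters of $Q$. Let $\cL=\bigotimes_{\chi\ne1}\chi^*\cO(e)$ be the corresponding line bundle on $\cE_Q$, with canonical section $a$. Then $\iota_Q(a)$ is $R_Q\otimes(S^0\to S^\rho)$. If $\cP$ is the family of proper subgroups of $Q$, then $\widetilde E\cP=S^{\infty\rho}$. We use the same notation for its restriction along any $A\to Q$. Its $L$-fixed points are $S^0$ if $L$ surjects onto $Q$, and are contractible otherwise.

\subsection{Norms away from the proper subgroups}\label{sec:geometric}
Throughout this subsection we assume that $a$ is invertible on $C$ and that $C$ is an algebra over a chart. Then $R[C]\simeq\widetilde E\cP\otimes R[C]$. The relative spectrum of $C$ is affine, and we also write $C$ for its ring of functions. The map $\Spec C\to\cE_Q$ classifies an oriented elliptic curve $E$ with a homomorphism $u\colon\widehat Q\to E$. Since $a$ is invertible, the sections $u(\chi)$ are pairwise disjoint. Let $H\subset E$ be their union.

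Let $\cT_Q\subset(\Glo_\ab)_{/\B Q}$ be the full subcategory on the projections $\B(T\times Q)\to\B Q$ with $T$ a torus. Its morphisms include the \emph{shears} $(t,x)\mapsto(t\phi(x),x)$ for $\phi\in\Hom(Q,T)$. Taking the fiber over the base point of $\B Q$ defines $\kappa\colon\cT_Q\to\cT$.

\begin{lem}\label{lem:tori}
The section $N_Q$ is left Kan extended from $\cT_Q^\op$.
\end{lem}
\begin{proof}
Fix $\B A\to\B Q$, and let $\cI$ be the category of maps $\gamma\colon\B A\to\B(T\times Q)$ over $\B Q$. It has finite products. Let $\cI'\subset\cI$ be the full subcategory of faithful maps, and choose $\gamma_0\in\cI'$. For any $\gamma\in\cI$, the natural maps
\[
\delta\longleftarrow\delta\times\gamma_0\longrightarrow\gamma\times\gamma_0
\]
show that the category of maps $\delta\to\gamma$ with $\delta\in\cI'$ is weakly contractible. Hence $\cI'^{\,\op}\to\cI^\op$ is cofinal. Taking $\gamma$ terminal shows that $\cI'$ is weakly contractible. For $\gamma\in\cI'$, the map $\gamma^*(N_Q)_{T\times Q}\to(N_Q)_A$ is an equivalence. So $(N_Q)_A$ is the required colimit.
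\end{proof}

\begin{lem}\label{lem:linear}
\begin{enumerate}
\item For a surjection $A\to Q$ with kernel $K$, the symmetric monoidal functor
\[
\Phi_A=R[C]_A\otimes N_K^A(-)\colon\Sp^K\longrightarrow\Mod_{R[C]_A}(\Sp^A)
\]
preserves colimits.
\item For $A=T\times Q$, the functor $\iota_A$ identifies the target of $\Phi_A$ with $\QCoh(E_T)$. This is natural on $\cT_Q$, where we regard $E_T$ as $\cE_{T\times Q}\times_{\cE_Q}\Spec C$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $X$ be a pointed $K$-space. By \eqref{eq:fixed}, the $L$-fixed points of $\widetilde E\cP\wedge N_K^AX$ are $X^{L\cap K}$ if $L$ surjects onto $Q$, and are contractible otherwise. So $\Phi_A\Sigma^\infty$ preserves colimits. Hence so does $X\mapsto\Phi_A(S^{-V}\wedge X)$ for each representation $V$. It follows that $\Phi_A$ is exact on compact objects. It also preserves filtered colimits.

(2) Full faithfulness follows from Lemma~\ref{lem:iota} by passing to $C$-modules. The target is generated by the objects $R[C]_A\otimes D(A/L_+)$, which vanish unless $L$ surjects onto $Q$. If it does, then $A/L$ is a torus, and the generator is the image of the pullback of $e_*\cO$ along $E_T\to\cE_{A/L}$.
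\end{proof}

\begin{lem}\label{lem:quotient}
The left Kan extension of $T\mapsto E_T$ along $\kappa$, formed in \'etale sheaves over $C$, is $E'_\bullet$ for an oriented elliptic curve $E'=E/H$. The quotient map $q\colon E\to E'$ is \'etale and preserves orientations.
\end{lem}
\begin{proof}
The map induced by $\kappa$ on mapping spaces is the restriction
\[
\Map(\B T_1\times\B Q,\B T)\longrightarrow\Map(\B T_1,\B T).
\]
It is a principal bundle for the group $\Hom(Q,T)$ of shears. So the presheaf $\Map(\kappa(-),\B T)$ on $\cT_Q$ is the quotient of a representable by this group, and the Kan extension has value $E_T/\Hom(Q,T)$. A shear $\phi$ acts on $E_T=\Hom(\widehat T,E)$ by translation by $u\circ\widehat\phi$. The resulting functor on $\cT$ preserves finite products, so by (E1) it comes from a preoriented abelian group object $E'=E/H$.

As $H$ acts freely, $E'$ is a scheme and $q$ is a finite \'etale torsor. Thus $E'$ is flat over $C$, and its underlying scheme is the elliptic curve $E^\heartsuit/H^\heartsuit$. Restricting the unit of the Kan extension along $\B T\mapsto\B(T\times Q)$ shows that $q$ preserves preorientations. Being \'etale, $q$ identifies the dualizing lines and hence the Bott maps. So $E'$ is oriented.
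\end{proof}

\begin{prop}\label{prop:geometric}
Under the assumptions of this subsection, $\Map(N_Q,R[C])$ is contractible. The functor on modules induced by its point at $T\times Q$ is pullback along $E_T\xrightarrow{q}E'_T\to\cE_T$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:tori} we may compute the mapping space over $\cT_Q^\op$. By Lemma~\ref{lem:linear}, the functors $\Phi_{T\times Q}$ form a transformation
\[
\Phi\colon\Sp^{\kappa(\bullet)}\longrightarrow\QCoh(E_\bullet)
\]
of functors $\cT_Q^\op\to\PrL$. A map $N_Q\to R[C]$ is then a map of sections $\Phi(R\circ\kappa)\to\cO$. By the universal property of module categories \cite[\S4.8.5]{HA}, this is the same as a factorization of $\Phi$ through
\[
\Mod_{R\circ\kappa}(\Sp^{\kappa(\bullet)})=\QCoh(\cE_{\kappa(\bullet)}).
\]
The functor $\QCoh$ takes colimits of sheaves to limits. So by Lemma~\ref{lem:quotient}, the right Kan extension of $\QCoh(E_\bullet)$ along $\kappa^\op$ is $\QCoh(E'_\bullet)$. Thus $\Phi$ is adjoint to a transformation $F'\colon\Sp^\bullet\to\QCoh(E'_\bullet)$ over $\cT^\op$ with $q^*F'_T=\Phi_{T\times Q}$. Our space is the space of factorizations of $F'$ through $F$. By Proposition~\ref{prop:rigid}, it suffices to show that $F'$ is admissible.

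For $T=\T^r$, the map $F'_T(DT_+)\to e_*\cO$ is an external tensor power of the map for $\T$, so we take $T=\T$. We may check that it is an equivalence after applying $q^*$. The target becomes $q^*e_*\cO=\cO_H$. The source becomes
\[
\Phi_{\T\times Q}(D\T_+)=R[C]_{\T\times Q}\otimes D(\Map(Q,\T)_+),
\]
where the action is $((t,x)\psi)(y)=t\psi(yx)$. If the stabilizer of $\psi$ surjects onto $Q$, then $\psi(yx)/\psi(y)$ is independent of $y$ for each $x$, so $\psi$ is a constant multiple of a character. Therefore
\[
\coprod_{\chi\in\widehat Q}\T\cdot\chi\longrightarrow\Map(Q,\T)
\]
becomes an equivalence after adding base points and smashing with $\widetilde E\cP$. The group $\T\times Q$ acts on the circle $\T\cdot\chi$ through the character $(t,x)\mapsto t\chi(x)$. By admissibility of $F$, this circle contributes the structure sheaf of the section $-u(\chi)$ of $E$.

So the source is also $\cO_H$, as a commutative algebra in $\QCoh(E)$, and our map is an algebra endomorphism of $\cO_H$. Since $\cO_E\to\cO_H$ is surjective on homotopy sheaves, any such endomorphism is an equivalence.
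\end{proof}

\subsection{Isotropy separation}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
First suppose only that $a$ is invertible on $C$. By (E3), every $\TMF$-module $M$ is the limit of the modules $M\otimes_\TMF O$ over all charts $O$. Applying this to fixed points gives $R[C]=\lim_OR[C\otimes_\TMF O]$. The claim then follows from Proposition~\ref{prop:geometric}. This covers $Q=1$, where $a=1$.

In general we induct on $|Q|$. Let $C^\wedge$ be the $a$-adic completion of $C$. The functor $R[-]$ is exact on underlying objects, so it takes the fracture square of $C$ to a pullback
\[
\xymatrix{R[C]\ar[r]\ar[d]&R[C[a^{-1}]]\ar[d]\\R[C^\wedge]\ar[r]&R[C^\wedge[a^{-1}]].}
\]
The spaces of maps from $N_Q$ to the two objects on the right are contractible by the first paragraph. It remains to treat $S=R[C^\wedge]$.

We claim that $S_A\simeq F(E\cP_+,S_A)$ for every $\B A\to\B Q$. Equivalently, $\lim_n(S^{-n\rho}\otimes S_A)^L=0$ for each $L\subset A$. Write $\alpha\colon L\to Q$ for the composite. Lemma~\ref{lem:iota} and the projection formula give
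\[
(S^{-n\rho}\otimes S_A)^L=\Gamma(\cE_Q,\ \alpha_*\cO\otimes C^\wedge\otimes\cL^{-n}).
\]
If $\alpha$ is not surjective, then $S^0\to S^\rho$ is $L$-equivariantly null, so the limit vanishes. If $\alpha$ is surjective, write $L=T\times L'$ with $L'$ finite. The map $\cE_{L'}\to\cE_Q$ is finite flat, being a composite of base changes of multiplication maps of $\cE$. The pushforward of $\cO$ along $\cE_T\to\cM$ is dualizable. Hence $\alpha_*\cO$ is dualizable, and tensoring with it commutes with limits. The limit vanishes because $C^\wedge$ is complete. This proves the claim.

The nonsurjective maps $\B L\to\B Q$ are exactly the objects of $(\Glo_\ab)_{/Y}$ for
\[
Y=E\cP\sq Q=\operatorname*{colim}_{Q/Q',\ Q'\ne Q}\B Q'.
\]
The right Kan extension of $S|_Y$ has, at $A$, a limit indexed by the maps $\B L\to\B A$ that are not surjective onto $Q$. Factoring such maps through their images shows that the faithful ones suffice. The limit over these is $F(E\cP_+,S_A)$. By the claim, $S$ is therefore right Kan extended from $Y$. Now \eqref{eq:descent} gives
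\[
\Map(N_Q,S)\simeq\lim_{Q/Q',\ Q'\ne Q}\Map_{\cD_\ab(\B Q')}(N_Q|_{\B Q'},S|_{\B Q'}).
\]
Here $N_Q|_{\B Q'}$ is a coproduct of $[Q:Q']$ copies of $N_{Q'}$, and $S|_{\B Q'}=R[C^\wedge|_{\cE_{Q'}}]$. Every term of the limit is contractible by induction.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Proposition~\ref{prop:criterion}, Lemma~\ref{lem:consistent}, and the discussion after Definition~\ref{def:normed}, it suffices to show that $\Map(f_\otimes R|_{Y'},R|_Y)$ is contractible for every finite cover $f\colon Y'\to Y$.

Since $R$ is right Kan extended from abelian groups, we may compute in $\cD_\ab(Y)$. By \eqref{eq:descent} we may take $Y=\B G$ with $G$ abelian. The norm is the coproduct of the norms from the components of $Y'$, so we may also take $Y'=\B K$. Let $p\colon G\to Q=G/K$ be the projection. Then $f_\otimes R|_{Y'}=p^*N_Q$, and our space is $\Map(N_Q,p_*R|_{\B G})$, where $p_*$ is right Kan extension.

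As $p$ is surjective, $\B A\times_{\B Q}\B G=\B(A\times_QG)$ for every $A\to Q$. Hence $(p_*R|_{\B G})_A$ is the $A$-spectrum of $K$-fixed points of $R_{A\times_QG}$. Put $C=p_*\cO_{\cE_G}\in\CAlg(\QCoh(\cE_Q))$. The counit $p^*C\to\cO$ gives a map $R[C]\to p_*R|_{\B G}$. On $L$-fixed points, for $\alpha\colon L\subset A\to Q$, it is
\[
\Gamma(\cE_L,\alpha^*p_*\cO)\longrightarrow\Gamma(\cE_{L\times_QG},\cO).
\]
The exact sequence $0\to\widehat Q\to\widehat L\oplus\widehat G\to\widehat{L\times_QG}\to0$ shows that $\cE_{L\times_QG}=\cE_L\times_{\cE_Q}\cE_G$. So this map is an equivalence by base change, and Theorem~\ref{thm:key} applies.
\end{proof}

\section{Comparison with the geometric power operations}

We now read off the norms from Proposition~\ref{prop:geometric} and evaluate them on complex elliptic curves.

\subsection{Norms and isogenies}
Let $K\subset A$ be finite abelian groups and put $Q=A/K$. Let $C$, $E$, $H$, and $E'=E/H$ be as in Section~\ref{sec:geometric}. The ring $C_A=(R[C]_A)^A$ is the ring of functions on $\cE_A\times_{\cE_Q}\Spec C$. This scheme classifies extensions of $u$ to $\widehat A$. Each extension, again written $u$, induces a homomorphism $\bar u\colon\widehat K=\widehat A/\widehat Q\to E'$.

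\begin{thm}\label{thm:isogeny}
There is a map $\Spec C_A\to E'_K$ over $C$, given on underlying schemes by $u\mapsto\bar u$, such that the induced ring map $\nu\colon\TMF^K\to C_A$ has the following property. Let $W$ be a space with trivial action and let $y\in\TMF^0_K(W)=(\TMF^K)^0(W)$. Then the restriction of $N_K^A(y)$ along the diagonal $W\to\Map_K(A,W)$ has image $\nu_*(y)$ in $C_A^0(W)$.
\end{thm}
\begin{proof}
The composite $N_K^AR_K\to R_A\to R[C]_A$ is the value at $A$ of the unique map $N_Q\to R[C]$. It extends $\Phi_A$ to a symmetric monoidal left adjoint
\[
\Theta_A\colon\Mod_{R_K}(\Sp^K)\longrightarrow\Mod_{R[C]_A}(\Sp^A).
\]
These functors are defined for all abelian compact Lie groups surjecting onto $Q$, and are natural in them. Let $\nu$ be the map induced by $\Theta_A$ on endomorphisms of the unit. The diagonal induces the assembly map $W_+\otimes\Phi_A(\one)\to\Phi_A(W_+)$, and $\Theta_A$ preserves colimits. So applying $\Theta_A$ to $y\colon W_+\otimes R_K\to R_K$ gives the stated property.

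We have $\QCoh(\cE_K)=\Mod_{\TMF^K}$, and $\Theta_A\iota_K$ is extension of scalars along $\nu$ followed by $\iota_A$. By Proposition~\ref{prop:geometric} and naturality for $A\to Q$, the map $\nu$ lies over the map $\TMF\to C$ classifying $E'$. It thus corresponds to a map $\Spec C_A\to E'_K$ over $C$.

Choose an embedding $\gamma\colon A\to T$ in a torus. Naturality for $(\gamma,\mathrm{pr})\colon A\to T\times Q$, together with Proposition~\ref{prop:geometric} and Lemma~\ref{lem:mono}, gives a commutative square
\[
\xymatrix{\Spec C_A\ar[r]^-{\gamma}\ar[d]&E_T\ar[d]^q\\E'_K\ar[r]^-{\gamma|_K}&E'_T.}
\]
On underlying schemes the bottom map is a closed immersion, so the square determines the left map. The map $u\mapsto\bar u$ makes the square commute.
\end{proof}

\subsection{The character of the total power operation}\label{sec:character}
Let $G$ be finite and let $X$ be a compact $G$-manifold. An element $\omega$ of the ring $\Ell_G(X)$ of \cite[\S5.1]{BBS} assigns to a lattice $\Lambda\subset\C$ and a homomorphism $h\colon\Lambda\to G$ a class
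\[
\omega(\Lambda,h)\in\bigoplus_jH^{2j}(X^{h(\Lambda)};\C).
\]
The assignment is invariant under conjugation, and the component of degree $2j$ is a weakly holomorphic function of $\Lambda$ of weight $j$. Invariance under $\mathrm{SL}_2(\mathbb Z)$ is expressed here by not choosing a basis of $\Lambda$.

For $h\colon\Lambda\to G\wr\Sigma_n$, decompose $\underline n=\coprod_kI_k$ into $\Lambda$-orbits and choose $i_k\in I_k$. Let $\Lambda_k$ be the stabilizer of $i_k$, and let $h_k\colon\Lambda_k\to G$ be the $i_k$th coordinate of $h$. Projection to the coordinates $i_k$ identifies $(X^{\times n})^{h(\Lambda)}$ with $\prod_kX^{h_k(\Lambda_k)}$. The geometric power operation is computed in \cite[\S5.3]{BBS} to be
\begin{equation}\label{eq:bbs}
\PP_n(\omega)(\Lambda,h)=\prod_k[\Lambda:\Lambda_k]^{\deg/2}\,\omega(\Lambda_k,h_k).
\end{equation}

We recall the character map, the elliptic form of the construction of \cite{HKR}. Identify $\C/\Lambda$ with $\Hom(\Lambda,\T)$ by the pairing
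\begin{equation}\label{eq:pairing}
(z,\lambda)\longmapsto\exp\bigl(2\pi i\operatorname{Im}(\bar z\lambda)/\operatorname{vol}(\Lambda)\bigr).
\end{equation}
A homomorphism $h\colon\Lambda\to A$ to a finite abelian group dualizes to $u\colon\widehat A\to\C/\Lambda$, which is a complex point of $\cE_A^\heartsuit$. The Bott map identifies $\pi_{2j}\cO$ with the $j$th power of the Hodge bundle. Evaluating at this point and trivializing by $dz$ gives maps $\pi_{2j}\TMF^A\to\C$. For $h\colon\Lambda\to G$ with image $A$, define $\ch(x)(\Lambda,h)$ to be the image of $x$ under
\[
\TMF^0_G(X)\to(\TMF^A)^0(X^A)\to\bigoplus_jH^{2j}(X^A;\pi_{2j}\TMF^A\otimes\mathbb Q)\to\bigoplus_jH^{2j}(X^A;\C).
\]
The middle arrow is the even part of the Chern--Dold character. Sections of powers of the Hodge bundle on $\cE_A^\heartsuit$ are weakly holomorphic modular forms with level structure, so $\ch(x)\in\Ell_G(X)$. The map $\ch$ is multiplicative. By (E1), it is natural in $X$ and in all homomorphisms of finite groups.

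\begin{proof}[Proof of Theorem C]
Fix $h\colon\Lambda\to G\wr\Sigma_n$ with image $A$. Let $K_k\subset A$ be the stabilizer of $i_k$, and let $\mathrm{ev}_k\colon K_k\to G$ be the $i_k$th coordinate. The pullback of the cover in \eqref{eq:span} to $\B A$ is $\coprod_k\B K_k$. Hence
\[
\mathrm{res}_AP_n(x)=\prod_kN_{K_k}^A(\mathrm{ev}_k^*x)\qquad\text{on}\qquad X^{\times n}\cong\prod_k\Map_{K_k}(A,X).
\]
The $A$-fixed points of the $k$th factor are the diagonal copy of $X^{K_k}$. Moreover $\Lambda_k=h^{-1}(K_k)$ and $h_k=\mathrm{ev}_k\circ h|_{\Lambda_k}$. By \eqref{eq:bbs} and the multiplicativity and naturality of $\ch$, it suffices to prove the following. Let $K\subset A$ have index $m$, put $\Lambda'=h^{-1}(K)$, and let $y\in\TMF^0_K(W)$ for a finite complex $W$ with trivial action. Then
\begin{equation}\label{eq:goal}
\ch(N_K^Ay)(\Lambda,h)=m^{\deg/2}\,\ch(y)(\Lambda',h|_{\Lambda'}).
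\end{equation}

As $h\colon\Lambda\to A$ is surjective, $u\colon\widehat A\to\C/\Lambda$ is injective. Put $Q=A/K$, choose a chart $O$ through $\C/\Lambda$, and let $C=O\otimes_\TMF\cO_{\cE_Q}[a^{-1}]$. Evaluation at $(\C/\Lambda,u)$ then factors through $\pi_*C_A$. By Theorem~\ref{thm:isogeny} and the naturality of the Chern--Dold character, it remains to compute $\nu$ on homotopy groups at this point.

The subgroup $H=u(\widehat Q)$ is the kernel of the restriction $\Hom(\Lambda,\T)\to\Hom(\Lambda',\T)$. Since $\operatorname{vol}(\Lambda')=m\operatorname{vol}(\Lambda)$, the pairing \eqref{eq:pairing} identifies this restriction with
\[
q\colon\C/\Lambda\longrightarrow\C/\Lambda',\qquad z\longmapsto mz.
\]
The induced homomorphism $\bar u\colon\widehat K\to\C/\Lambda'$ is dual to $h|_{\Lambda'}$. As $q$ preserves orientations, the identifications of $\pi_{2j}C$ with the $j$th powers of the Hodge bundles of $E'$ and of $E$ are related by $q^*$. Finally, $q^*dz=m\,dz$. So if a class in $\pi_{2j}\TMF^K$ has value $c\,dz^j$ at $(\C/\Lambda',\bar u)$, then its image under $\nu$ has value $m^jc\,dz^j$ at $(\C/\Lambda,u)$. This proves \eqref{eq:goal}.
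\end{proof}

\appendix

\section{Norms for compact Lie groups}\label{app:norms}

We recall how to construct $\Sp^\bullet$ on $\Span(\G)$. The method is that of Bachmann and Hoyois \cite{BH}, and for finite groups it gives their functor. A thorough treatment of finite-index norms for compact Lie groups is given in \cite{HJS}.

Let $\cS_Y$ be the category of global spaces with a faithful map to $Y$. For $Y=\B G$ this is the category of $G$-spaces. Pullback makes $\cS_Y$ contravariant in $Y$. For a finite cover $f\colon Y'\to Y$, the functor $f^*$ has a right adjoint given by
\[
(f_*X)(U)=\prod_{U'\in\pi_0(U\times_YY')}X(U').
\]
This formula shows that $f_*$ satisfies base change. Unfurling \cite[Example 3.4]{HHLN} therefore extends $Y\mapsto\cS_Y$ to $\Span(\G)$. By equivariant triangulation \cite{Illman}, the functors $g^*$ and $f_*$ preserve the subcategories $\mathcal K_Y$ of compact objects. They also preserve summand inclusions and pullbacks along them. So they act on the categories $\mathcal K_{Y+}$ of compact objects with a disjoint base point.

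Now adjoin sifted colimits freely to obtain categories $\cP_\Sigma(\mathcal K_{Y+})$. Restriction to orbits is a localization $\cP_\Sigma(\mathcal K_{Y+})\to\cS_{Y,*}$. Formula \eqref{eq:fixed} holds on $\cP_\Sigma(\mathcal K_{Y+})$, because it holds on $\mathcal K_{Y+}$ and both sides preserve sifted colimits. Likewise, the value of $g^*X$ on an orbit is the value of $X$ on its image. Hence $f_\otimes$ and $g^*$ preserve the maps that are equivalences on orbits, and the functor descends to $Y\mapsto\cS_{Y,*}$. It preserves finite products, so the fold maps make it take values in symmetric monoidal categories.

The norm so obtained is the indexed smash product, since both preserve sifted colimits and they agree on $\mathcal K_{Y+}$. In particular it preserves compact objects and representation spheres. Pass to compact objects, invert the representation spheres in symmetric monoidal categories, and take Ind-objects. Each step is functorial, and the result at $\B G$ is $\Sp^G$ \cite[Appendix C]{GM}.

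\section{A proof of Lemma~\ref{lem:unique}}\label{app:unique}

Let $\mathrm{Tor}=\cT_{\pt/}$ be the ordinary category of tori. For a torus $T$, let $\cZ_T\subset\cS_{\B T}$ be the full subcategory of tori on which $T$ acts by translation through a homomorphism. It contains the orbits and is closed under finite products.

The presheaf category $\cP(\cZ_T)$ has $\cS_{\B T}$ as a symmetric monoidal localization, and $\Sp^T$ is obtained from $\cS_{\B T}$ by adding base points and inverting spheres. Thus $\cP(\cZ_T)\to\Sp^T$ is an epimorphism of presentably symmetric monoidal categories. The objects of $\cZ_T$ become dualizable in $\Sp^T$, and the monoidal structure of $\cZ_T^\op$ is cocartesian. Hence sending a functor $F_T\colon\Sp^T\to\cC'$ to $Z\mapsto F_T(DZ_+)$ defines a monomorphism
\[
\Map_{\PrL}(\Sp^T,\cC')\longrightarrow\Map(\cZ_T^\op,\CAlg(\cC')),
\]
natural in $\B T$ and $\cC'$. Taking ends, we obtain a monomorphism from the space of transformations $\Sp^\bullet\to\cC$ to the space of transformations $\cZ_\bullet^\op\to\CAlg(\cC)$.

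Next, sending a diagram $\B T\to\B T_1\leftarrow\pt$ to its pullback defines an essentially surjective functor
\[
\cT_{\B T/}\times_{\cT}\mathrm{Tor}\longrightarrow\cZ_T,
\]
natural in $\B T$. We check that it is fully faithful. For homomorphisms $\alpha_i\colon T\to T_i$, the mapping space in the source is
\[
\{\phi\colon T_1\to T_2\mid\phi\alpha_1=\alpha_2\}\times T_2,
\]
and it maps to the affine $T$-equivariant maps $T_1\to T_2$. Both spaces are nonempty exactly when $\ker\alpha_1\subset\ker\alpha_2$, since the subtorus $\alpha_1(T)$ is a direct factor of $T_1$. In that case the equivariant maps form a torsor under
\[
\Map(T_1/\alpha_1T,T_2)\simeq\Hom(T_1/\alpha_1T,T_2)\times T_2,
\]
and the affine ones form a torsor under the right-hand side. So the functor is an equivalence.

It follows that $\cZ_\bullet^\op$ classifies the free cocartesian fibration on $\mathrm{Tor}^\op\to\cT^\op$. By its universal property \cite[Theorem 4.5]{GHN}, transformations $\cZ_\bullet^\op\to\CAlg(\cC)$ are the same as sections of $\CAlg(\cC)$ over $\mathrm{Tor}^\op$. We have shown that
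\[
F\longmapsto\bigl(T\mapsto F_T(DT_+)\bigr)
\]
is a monomorphism into the space of such sections.

The value of this section at the trivial torus is the initial algebra $\one$. There is exactly one homomorphism $1\to T$, so the right Kan extension of $\one$ from the trivial torus has value $e_*\one$ at $T$. Thus $F$ is admissible if and only if its section is this right Kan extension. Such sections form a contractible union of components \cite[Proposition 4.3.2.15]{HTT}. The preimage of a contractible component under a monomorphism is empty or contractible. \qed

\begin{thebibliography}{HHLN}

\bibitem[And]{Ando} M. Ando, \emph{Isogenies of formal group laws and power operations in the cohomology theories $E_n$}, Duke Math. J. 79 (1995).

\bibitem[AHS]{AHS} M. Ando, M. J. Hopkins, and N. P. Strickland, \emph{The sigma orientation is an $H_\infty$ map}, Amer. J. Math. 126 (2004).

\bibitem[BH]{BH} T. Bachmann and M. Hoyois, \emph{Norms in motivic homotopy theory}, Ast\'erisque 425 (2021).

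\bibitem[BDL]{BDL} W. Balderrama, J. M. Davies, and S. Linskens, \emph{An algebraic model for rational ultracommutative rings}, arXiv:2605.06515.

\bibitem[BBS]{BBS} T. Barthel, D. Berwick-Evans, and N. Stapleton, \emph{Power operations in the Stolz--Teichner program}, arXiv:2006.09943.

\bibitem[BS]{BS} T. Barthel and N. Stapleton, \emph{The character of the total power operation}, Geom. Topol. 21 (2017).

\bibitem[Gan]{Ganter} N. Ganter, \emph{Stringy power operations in Tate K-theory}, arXiv:math/0701565.

\bibitem[GHN]{GHN} D. Gepner, R. Haugseng, and T. Nikolaus, \emph{Lax colimits and free fibrations in $\infty$-categories}, Doc. Math. 22 (2017).

\bibitem[GLP]{GLP} D. Gepner, S. Linskens, and L. Pol, \emph{Global 2-rings and genuine refinements}, arXiv:2407.05124.

\bibitem[GM]{GM} D. Gepner and L. Meier, \emph{On equivariant topological modular forms}, Compos. Math. 159 (2023).

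\bibitem[GP]{GP} D. Grady and D. Pavlov, \emph{Extended field theories are local and have classifying spaces}, arXiv:2011.01208.

\bibitem[Gre]{Gregoric} R. Gregoric, \emph{Even periodization of spectral stacks}, arXiv:2504.16410.

\bibitem[GN]{GN} D. Grossman-Naples, \emph{Isogenies of oriented elliptic curves}, arXiv:2610.30376.

\bibitem[HHLN]{HHLN} R. Haugseng, F. Hebestreit, S. Linskens, and J. Nuiten, \emph{Two-variable fibrations, factorisation systems and $\infty$-categories of spans}, Forum Math. Sigma 11 (2023).

\bibitem[HJS]{HJS} K. Hilman, B. Juran, and N. Stewart, \emph{Normed idempotence of spectra and distributivity in equivariant higher algebra}, arXiv:2610.22074.

\bibitem[HKR]{HKR} M. J. Hopkins, N. J. Kuhn, and D. C. Ravenel, \emph{Generalized group characters and complex oriented cohomology theories}, J. Amer. Math. Soc. 13 (2000).

\bibitem[Ill]{Illman} S. Illman, \emph{The equivariant triangulation theorem for actions of compact Lie groups}, Math. Ann. 262 (1983).

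\bibitem[LLP]{LLP} T. Lenz, S. Linskens, and P. P\"utzst\"uck, \emph{Norms in equivariant homotopy theory}, arXiv:2503.02839.

\bibitem[LMN]{LMN} S. Linskens, L. Meier, and F. Neugebauer, \emph{Classifying equivariant cohomology theories via spectral algebraic geometry}, arXiv:2612.04143.

\bibitem[LNP]{LNP} S. Linskens, D. Nardin, and L. Pol, \emph{Global homotopy theory via partially lax limits}, Geom. Topol. 29 (2025).

\bibitem[HTT]{HTT} J. Lurie, \emph{Higher topos theory}, Ann. of Math. Studies 170, 2009.

\bibitem[HA]{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[Ell]{Ell2} J. Lurie, \emph{Elliptic cohomology II: Orientations}, 2018.

\bibitem[Ker]{Kerodon} J. Lurie, \emph{Kerodon}, \url{https://kerodon.net}.

\bibitem[MM]{MM} A. Mathew and L. Meier, \emph{Affineness and chromatic homotopy theory}, J. Topol. 8 (2015).

\bibitem[MNN]{MNN} A. Mathew, N. Naumann, and J. Noel, \emph{Nilpotence and descent in equivariant stable homotopy theory}, Adv. Math. 305 (2017).

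\end{thebibliography}

\end{document}
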